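\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbf E}

\begin{document}

\title{On Dense Kazhdan Subgroups of Compact Simple Lie Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a finitely generated group with Kazhdan's property (T) that maps with dense image to every compact connected simple Lie group of rank at least two. The restriction on the rank is necessary. It follows that every compact connected simple Lie group has a set of at most $k$ elements with spectral gap at least $\varepsilon$, where $k$ and $\varepsilon$ are absolute constants. The proof is based on the projections $P^A$ onto the vectors fixed by local subgroups of certain groups of generalized reflections. Using the root system $E_8$, we show that in every unitary representation these projections satisfy the law $P^AP^B=P^{A\cup B}$ up to a small error, provided that most of $A$ lies in $B$.
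\end{abstract}

\noindent{\small MSC: 22D55, 22C05, 22E40, 20H20.}

\section{Introduction}

A finite subset of a compact group $K$ has a \emph{spectral gap} if its averaging operator has norm less than one on the space $L^2_0(K)$ of functions with zero mean. This notion connects the representation theory of compact groups with invariant means, equidistribution, expander graphs, and quantum information theory.

The first examples in connected groups were found by Margulis \cite{Mar} and Sullivan \cite{Sul}, who used dense subgroups having property (T) as discrete groups. Every compact connected simple Lie group of rank at least two has such a subgroup \cite{Mar,Cor}. In rank one there are none \cite{Zim}, and the gap was obtained by Drinfeld \cite{Dri}. Later Bourgain and Gamburd \cite{BG} and Benoist and de Saxc\'e \cite{BS} established the gap for topological generators with algebraic entries. These results treat one Lie group at a time and give no bounds that are uniform in the rank.

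For finite simple groups uniform results are available. The non-Abelian finite simple groups form a family of expanders by the work of Kassabov \cite{KasS}, Kassabov, Lubotzky and Nikolov \cite{KLN}, and Breuillard, Green and Tao \cite{BGT}. Ershov, Jaikin-Zapirain and Kassabov \cite{EJK} proved that all finite simple groups of Lie type and rank at least two are quotients of a single Kazhdan group, called a \emph{mother group} of the family. In the present paper we solve the corresponding problem for Lie groups.

\bigskip\noindent{\bf Problem.} {\it Is there a single discrete Kazhdan group that maps with dense image to all compact connected simple Lie groups of rank at least two?}

\bigskip As far as we know, no Kazhdan group was known to have dense images in compact simple Lie groups of unbounded rank. The arithmetic groups of Margulis and Sullivan cannot serve, because of superrigidity. The method of \cite{EJ,EJK} relies on unipotent root subgroups, which compact Lie groups do not have.

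Our starting point is the work of Dudko and Medynets \cite{DM} on characters of full groups of Bratteli diagrams, continued in \cite{DM2}. To a set $A$ they attach the projection $P^A$ onto the vectors fixed by all group elements supported in $A$. For finite factor representations they prove that $P^AP^B=P^{A\cup B}$. They also control the effect of adding a small set to $A$ by moving this set to many disjoint positions \cite[Proposition 4.4 and Lemma 4.5]{DM}.

We apply this idea to groups $G_I(\Lambda)$ of $I\times I$ matrices, which are built from permutations and from reflections whose ``eigenvalues'' lie in a group $\Lambda$ (Definition \ref{DefGroups}). Every subset $A\subset I$ determines a local subgroup and hence a projection $P^A$. To prove property (T) we have to deal with all unitary representations, so no trace is available. Our first result says that the semigroup law survives in an approximate form.

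\begin{theorem}\label{ThmLaw}
Let $I=A\sqcup B\sqcup C$ be a finite set with $|B|\geq 1000$. Then, for every $\Lambda$ and every unitary representation of $G_I(\Lambda)$,
$$\|P^{A\cup B}P^{B\cup C}-P^{I}\|\leq 30\sqrt{|A|/|B|}.$$
\end{theorem}

This estimate allows us to glue Kazhdan groups along a chain of blocks of geometrically growing sizes. Choosing the blocks according to the digits of the dimension, we obtain the main result.

\begin{theorem}\label{ThmMain}
There is a finitely generated group with property (T) that admits a homomorphism with dense image to every compact connected simple Lie group of rank at least two.
\end{theorem}

\begin{corollary}\label{CorExp}
There are $k\in\mathbb N$ and $\varepsilon>0$ with the following property. Every compact connected simple Lie group $K$ contains elements $g_1,\ldots,g_m$, $m\leq k$, such that
$$\Big\|\frac1m\sum_{i=1}^m\pi(g_i)\Big\|\leq 1-\varepsilon$$
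for every continuous unitary representation $\pi$ of $K$ without non-zero invariant vectors.
\end{corollary}

For $K=SU(N)$ the corollary gives tensor product expanders, in the sense of Hastings and Harrow \cite{HH}, whose degree and gap depend neither on $N$ nor on the tensor power. Gaps that are uniform over large ranges of tensor powers have been studied intensively for $N=2^r$ in connection with random circuits, see in particular \cite{CHH}, and we claim no priority for gap estimates on $SU(2^r)$. Such estimates concern continuous representations of the compact groups. They do not give Theorem \ref{ThmMain}, which concerns all unitary representations of one discrete group.

\bigskip The paper is organized as follows. Section \ref{SecPrel} lists the results on property (T) that we use and defines the groups $G_I(\Lambda)$. Section \ref{SecAlg} contains lemmas on generation of these groups.

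In Section \ref{SecProj} we prove an inequality for $120$ projections indexed by the root lines of $E_8$. From it we derive Theorem \ref{ThmLaw}, and we show that $G_I(\Lambda)$ is a Kazhdan group when $\Lambda$ is one and $I$ is large. Averaging a local inequality over a Weyl group follows Kaluba, Kielak and Nowak \cite{KKN}. The passage from $I$ to a slightly larger set is a finite-size argument of the kind used by Knabe \cite{Kna} and by Carlen, Carvalho and Loss \cite{CCL}.

In Section \ref{SecSelf} we build a Kazhdan group $\Lambda$ for which the groups $G_I(\Lambda)$ are self-similar. In Section \ref{SecMother} we glue these groups together. The last step there is the small angle criterion of Dymara and Januszkiewicz \cite{DJ} and Ershov and Jaikin-Zapirain \cite{EJ}. Theorem \ref{ThmMain} and Corollary \ref{CorExp} are proved in Section \ref{SecLie}.

\section{Preliminaries}\label{SecPrel}

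All groups other than Lie groups are regarded as discrete. A Lie group is called simple if its Lie algebra is simple.

\subsection{Property (T)}

A group has \emph{property (T)}, or is a \emph{Kazhdan group}, if each of its unitary representations with almost invariant unit vectors has a non-zero invariant vector. Kazhdan groups are finitely generated and have finite Abelianization. The property passes to quotients, extensions, and subgroups of finite index. Our reference for these facts is \cite{BHV}. We will also need the following results.

\begin{theorem}\label{ThmKnown}
Let $\cR$ be a finitely generated unital associative ring.

(1) {\rm\cite{EJ}} For $q\geq3$ the group $EL_q(\cR)$ generated by the elementary matrices is a Kazhdan group.

(2) {\rm\cite{KasU}} The pair $(EL_2(\cR)\ltimes\cR^2,\cR^2)$ has relative property (T).

(3) {\rm(Serre, see \cite[Theorem 1.7.11]{BHV})} A countable central extension of a Kazhdan group is a Kazhdan group if it has finite Abelianization.

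(4) {\rm\cite{Mar,Cor}} Every compact connected simple Lie group of rank at least two has a dense Kazhdan subgroup.
\end{theorem}

Given a unitary representation $\pi$ of a group and a subgroup $H$, denote by $P(H)$ the orthogonal projection onto the space of $H$-fixed vectors. It belongs to $\pi(H)''$. If $H$ normalizes a subgroup $H'$, then $P(H')$ commutes with $\pi(H)$ and therefore with $P(H)$.

\begin{lemma}\label{LemCrit}
Let $\Gamma$ be generated by subgroups $H_1,\ldots,H_m$, each of which lies in a Kazhdan subgroup of $\Gamma$. Suppose that there is $c>0$ such that in every unitary representation the operator $\Delta=\frac1m\sum_i(1-P(H_i))$ satisfies $\Delta^2\geq c\Delta$. Then $\Gamma$ is a Kazhdan group.
\end{lemma}
\begin{proof}
Let $(\xi_\alpha)$ be a net of almost invariant unit vectors. Property (T) of a subgroup containing $H_i$ gives $(1-P(H_i))\xi_\alpha\to0$. Hence $0$ lies in the spectrum of $\Delta$. It is an isolated point, so $\ker\Delta\neq0$. This kernel is the space of $\Gamma$-invariant vectors.
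\end{proof}

\subsection{Generalized reflections and local subgroups}

Let $\cA$ be a unital associative real algebra and $I$ a finite set. We identify $M_I(\cA)$ with $M_I(\R)\otimes\cA$, and permutations of $I$ with their matrices. The standard basis of $\R^I$ is denoted by $(e_i)$. The \emph{support} of a matrix is the least $B\subset I$ such that the matrix agrees with the identity outside the block $B\times B$. Matrices with disjoint supports commute.

Let $\Pi\subset\R^I$ be a subspace with orthogonal projection $p_\Pi$. For $v\in\cA^\times$ set
$$v_\Pi=p_\Pi\otimes v+(1-p_\Pi)\otimes1 .$$
The map $v\mapsto v_\Pi$ is a homomorphism, and $gv_\Pi g^{-1}=v_{g\Pi}$ for every real orthogonal matrix $g$. Moreover,
\begin{equation}\label{EqAdd}
u_\Pi v_{\Pi'}=v_{\Pi'}u_\Pi\quad\mbox{and}\quad v_\Pi v_{\Pi'}=v_{\Pi\oplus\Pi'}\qquad\mbox{if }\Pi\perp\Pi'.
\end{equation}
For a line $\ell$, the matrix $(-1)_\ell$ is the usual reflection.

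A line is called \emph{admissible} if it is spanned by some $e_i$ or by a vector $\pm e_i\pm e_j\pm e_k\pm e_l$ with four distinct indices. For the two admissible lines $\ell,\ell'$ spanned by $(e_i-e_j)\pm(e_k-e_l)$ we have
\begin{equation}\label{EqDouble}
(-1)_\ell(-1)_{\ell'}=(i\;j)(k\;l).
\end{equation}

\begin{definition}\label{DefGroups}
Let $\Lambda$ be a subgroup of $\cA^\times$ containing $-1$. The transpositions of $I$ and the matrices $v_\ell$, with $v\in\Lambda$ and $\ell$ admissible, are called \emph{standard generators}. Denote by $F_I=F_I(\Lambda)$ the group they generate, and by $G_I=G_I(\Lambda)$ the normal closure of $\Alt(I)$ in $F_I$.

For $B\subset I$ we regard $G_B$ as a subgroup of $G_I$ supported in $B$ and call it a \emph{local subgroup}. In a unitary representation of $G_I$ we set $P^B=P(G_B)$.
\end{definition}

\begin{remark}\label{RemOrbit}
The reflection along $e_1+e_2+e_3+e_4$ sends $e_1$ to $\frac12(e_1-e_2-e_3-e_4)$. Thus $F_I(\{\pm1\})$ is transitive on admissible lines. For $|I|\geq4$, the group $F_I(\Lambda)$ is generated by this reflection and the group $\Lambda\wr\Sym(I)$ of monomial matrices over $\Lambda$.
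\end{remark}

\subsection{The root system $E_8$}

Set $\Omega=\F_2^3$. The vectors $\pm2e_i$ and $\sum_{i\in\omega}\pm e_i$, where $\omega$ runs over the $14$ affine planes of $\Omega$, form a root system of type $E_8$ in $\R^\Omega$, see \cite{CS}. Let $\cE$ be the set of the $120$ lines they span. All these lines are admissible.

Each line of $\cE$ is orthogonal to $63$ of the others and non-orthogonal to the remaining $56$. The Weyl group is transitive on $\cE$, and the stabilizer of a line is transitive on each of these two sets.

\begin{definition}
For a subgroup $L\subset\cA^\times$ set $L_\Pi=\{v_\Pi:v\in L\}$. Denote by $W(L)$ the subgroup of $GL_\Omega(\cA)$ generated by the groups $L_\ell$, $\ell\in\cE$.
\end{definition}

\section{Algebraic Properties of Local Subgroups}\label{SecAlg}

We will use repeatedly that a set of $3$-cycles generates $\Alt(I)$ if their supports form a connected hypergraph on $I$.

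\begin{lemma}\label{LemGen}
Let $|I|\geq16$.

(1) The group $F_I/G_I$ is Abelian.

(2) If $B\subset I$ and $|B|\geq7$, then $G_I=\langle\Alt(I),G_B\rangle$.

(3) If $I=B\cup C$, $B\cap C\neq\emptyset$, and $|B|,|C|\geq7$, then $G_I=\langle G_B,G_C\rangle$.
\end{lemma}
\begin{proof}
(1) Two standard generators have disjoint supports after one of them is conjugated by a suitable even permutation.

(2) Let $H$ be generated by the elements $g\tau g^{-1}$, where $\tau$ is a $3$-cycle and $g$ is a standard generator or the identity. The supports of $g$ and $\tau$ together have at most seven points, so an even permutation moves them into $B$. Hence $\Alt(I)\subset H\subset\langle\Alt(I),G_B\rangle$, and it suffices to show that $H$ is normal in $F_I$.

Let $x$ be one of the above generators of $H$ and $g$ a standard generator. Choose $\sigma\in\Alt(I)$ so that $\sigma g\sigma^{-1}$ and $x$ have disjoint supports. Then $h=(g\sigma g^{-1})\sigma^{-1}$ belongs to $H$, and $gxg^{-1}=hxh^{-1}\in H$. The set of standard generators is closed under inversion, so $H$ is normal.

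(3) This follows from (2), since $\Alt(B)$ and $\Alt(C)$ generate $\Alt(I)$.
\end{proof}

\begin{lemma}\label{LemSplit}
Let $|I|\geq16$. Let $\mathcal B$ be the Boolean algebra generated by the central idempotents $f\in\cA$ with $1-2f\in\Lambda$. If $1=f_1+\cdots+f_m$ is a partition of unity in $\mathcal B$, then
$$G_I(\Lambda)=G_I(f_1\Lambda)\times\cdots\times G_I(f_m\Lambda).$$
\end{lemma}
\begin{proof}
For a central idempotent $f$ write $g^f=gf+1-f$. We have to show that $g^f\in G_I$ for all $g\in G_I$ and $f\in\mathcal B$. The idempotents with this property are closed under products and complements. So we may assume that $1-2f\in\Lambda$.

We have $((-1)_\ell)^f=(1-2f)_\ell$. By (\ref{EqDouble}), $\sigma^f\in F_I$ for every $\sigma\in\Alt(I)$. Since $\Alt(I)$ is perfect, Lemma \ref{LemGen}(1) gives $\sigma^f\in G_I$. Finally, $(h\sigma h^{-1})^f=h\sigma^fh^{-1}\in G_I$ for $h\in F_I$, and the elements $h\sigma h^{-1}$ generate $G_I$.
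\end{proof}

We identify $M_I(M_J(\cA))$ with $M_{I\times J}(\cA)$. The sets $\{i\}\times J$ and $I\times\{j\}$ will be called rows and columns.

\begin{lemma}\label{LemBlocks}
(1) Let $\ell\subset\R^I$ be admissible. If $u\in F_J(\Lambda)$, then $u_\ell\in F_{I\times J}(\Lambda)$. If $u\in G_J(\Lambda)$, then $u_\ell\in G_{I\times J}(\Lambda)$.

(2) If $|J|\geq16$, then
$$W(G_J(\Lambda))=G_{\Omega\times J}(\Lambda)\quad\mbox{and}\quad W(\Lambda\wr\Sym(J))=F_{\Omega\times J}(\Lambda).$$
\end{lemma}
\begin{proof}
(1) For $\ell=\R e_i$ the matrix $u_\ell$ is a copy of $u$ on the $i$-th row. By Remark \ref{RemOrbit}, any other $u_\ell$ is conjugate to this one by $g\otimes1_J$ with $g\in F_I(\{\pm1\})$. The matrix $g\otimes1_J$ is the product of copies of $g$ on the columns, so it lies in $F_{I\times J}$.

(2) The inclusions from left to right follow from (1). Let $L$ be either $G_J(\Lambda)$ or $\Lambda\wr\Sym(J)$, and write $J=\{1,2,\ldots,|J|\}$. The group $L$ contains $\Alt(J)$. It also contains $z=\operatorname{diag}(-1,-1,1,\ldots,1)$, which is the commutator of a sign change and a $3$-cycle. The group $W(L)$ contains a copy of $L$ on each row.

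Take distinct $i,i'\in\Omega$ and an affine plane containing them. By (\ref{EqDouble}), for suitable $\ell,\ell'\in\cE$ the element $z_\ell z_{\ell'}$ acts on each of the first two columns as a double transposition exchanging $i$ and $i'$. It fixes the other columns. It therefore conjugates a $3$-cycle on $\{i\}\times\{1,3,4\}$ to a $3$-cycle meeting the rows $i$ and $i'$. Thus $\Alt(\Omega\times J)\subset W(L)$.

The first equality now follows from Lemma \ref{LemGen}(2). In the second case $W(L)$ contains all monomial matrices over $\Lambda$. It also contains the reflections $\operatorname{diag}(-1,1,\ldots,1)_\ell$, $\ell\in\cE$, so Remark \ref{RemOrbit} applies.
\end{proof}

\section{Orthogonal Projections}\label{SecProj}

All estimates in this section come from the following inequality. It holds without any assumption on the group $L$.

\begin{proposition}\label{PropE8}
Fix a unitary representation of $W(L)$. Set $R_\ell=1-P(L_\ell)$ and $\Delta=\frac1{120}\sum_{\ell\in\cE}R_\ell$. Then $\Delta^2\geq\frac1{15}\Delta$. In particular, if $L$ is a Kazhdan group, then so is $W(L)$.
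\end{proposition}
\begin{proof}
Fix an affine plane $\omega\subset\Omega$. The space $\R^\omega$ contains twelve lines of $\cE$. They form three \emph{frames}, that is, quadruples of mutually orthogonal lines: the coordinate lines, the lines with an even number of minus signs, and those with an odd number. Lines from different frames are not orthogonal. The same description applies to every image $\Pi$ of $\R^\omega$ under the Weyl group.

Fix such a space $\Pi$. For each of its frames $\Phi$ set $Y_\Phi=\sum_{\ell\in\Phi}R_\ell$, and let $Y$ be the sum of the three operators $Y_\Phi$.

\medskip\noindent{\bf Claim.} $\displaystyle Y^2+2\sum_\Phi Y_\Phi(Y_\Phi-1)\geq2Y$.

\medskip{\it Proof of the claim.} By (\ref{EqAdd}), the four projections $R_\ell$, $\ell\in\Phi$, commute. Hence the spectrum of $Y_\Phi$ lies in $\{0,1,2,3,4\}$, and every term on the left is positive. Again by (\ref{EqAdd}),
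\begin{equation}\label{EqFrame}
v_\Pi=\prod_{\ell\in\Phi}v_\ell\qquad\mbox{for every }v\in L\mbox{ and every frame }\Phi .
\end{equation}
Thus $L_\Pi$ lies in $W(L)$ and normalizes each of the twelve groups $L_\ell$. Consequently $P(L_\Pi)$ commutes with all twelve projections $R_\ell$. We may therefore check the claim separately on its kernel and on its range.

By (\ref{EqFrame}), a vector annihilated by $Y_\Phi$ is fixed by $L_\Pi$. So on the kernel of $P(L_\Pi)$ we have $Y_\Phi\geq1$ for every $\Phi$. Hence $Y\geq3$ and $Y^2\geq2Y$ there.

By (\ref{EqFrame}), a vector fixed by $L_\Pi$ and by three of the groups $L_\ell$, $\ell\in\Phi$, is fixed by the fourth. So on the range of $P(L_\Pi)$ the operator $Y_\Phi$ does not have the eigenvalue $1$. Hence $Y_\Phi(Y_\Phi-1)\geq Y_\Phi$ there. The claim follows.

\medskip Let $\Delta_\perp$ be the average of $R_\ell R_{\ell'}$ over the ordered pairs of orthogonal lines of $\cE$. Let $\Delta_\angle$ be the same average over the ordered pairs of distinct non-orthogonal lines. The space $\Pi$ contains $36$ pairs of the first kind and $96$ pairs of the second. The Weyl group is transitive on the pairs of each kind, so averaging the claim over $\Pi$ gives
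$$(12\Delta+36\Delta_\perp+96\Delta_\angle)+72\Delta_\perp\geq24\Delta .$$
This means that $9\Delta_\perp+8\Delta_\angle\geq\Delta$. Therefore
$$120\Delta^2=\Delta+63\Delta_\perp+56\Delta_\angle\geq8\Delta .$$
The last statement follows from Lemma \ref{LemCrit}.
\end{proof}

Next we record an elementary estimate. Let $J$ be a finite set, $1\leq k\leq|J|/2$, and let $S$ be a uniformly random $k$-element subset of $J$. We write $\E$ for the expectation over $S$. For $i\in J$ set
$$f_i(S)=\frac{\mathbf 1_{\{i\notin S\}}}{1-k/|J|}-1 .$$
Then $\sum_if_i=0$ and $\E f_i^2=k/(|J|-k)\leq1$. By symmetry, $\E f_if_j=-\E f_i^2/(|J|-1)$ for $i\neq j$. So the Gram matrix of the functions $f_i$ has norm at most $2$. Thus, for vectors $\eta_i$ and $\zeta(S)$ in a Hilbert space, we have the mutually adjoint inequalities
\begin{equation}\label{EqBessel}
\E\Big\|\sum_if_i(S)\eta_i\Big\|^2\leq2\sum_i\|\eta_i\|^2,\qquad
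\sum_i\|\E f_i(S)\zeta(S)\|^2\leq2\,\E\|\zeta(S)\|^2 .
\end{equation}

\begin{proposition}\label{PropHalf}
Let $|I|\geq1000$ and $k=4\lfloor|I|/8\rfloor$. Fix a unitary representation of $G_I(\Lambda)$, and let $\Delta_I$ be the average of $1-P^S$ over the $k$-element subsets $S\subset I$. Then $\Delta_I\geq\frac1{20}(1-P^I)$.
\end{proposition}
\begin{proof}
For $J\subset I$ with $|J|\geq2k$, let $\Delta_J$ be the average of $1-P^S$ over the $k$-element subsets of $J$. By Lemma \ref{LemGen}, the kernel of $\Delta_J$ is the range of $P^J$. So the inequalities $\Delta_J\geq c(1-P^J)$ and $\Delta_J^2\geq c\Delta_J$ are equivalent.

(1) Let $|J|=2k$. Identify $J$ with $\Omega\times J_0$ and put $L=G_{J_0}(\Lambda)$. By Lemma \ref{LemBlocks}(2), $G_J=W(L)$. For $\ell\in\cE$ choose an affine plane $\omega$ with $\ell\subset\R^\omega$, and set $S_\ell=\omega\times J_0$. Then $|S_\ell|=k$, and $L_\ell\subset G_{S_\ell}$ by Lemma \ref{LemBlocks}(1). Proposition \ref{PropE8} gives
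$$\frac1{120}\sum_{\ell\in\cE}(1-P^{S_\ell})\geq\frac1{120}\sum_{\ell\in\cE}R_\ell\geq\frac1{15}(1-P^J).$$
Averaging over all identifications, we get $\Delta_J\geq\frac1{15}(1-P^J)$.

(2) Let $|J|>2k$, and assume that $\Delta_{J\setminus\{i\}}^2\geq c\Delta_{J\setminus\{i\}}$ for all $i\in J$. Fix a vector $\xi$ and put $\zeta(S)=(1-P^S)\xi$. Then
$$\Delta_{J\setminus\{i\}}\xi=\Delta_J\xi+\E f_i(S)\zeta(S)\quad\mbox{and}\quad\E\|\zeta(S)\|^2=(\Delta_J\xi,\xi).$$
Since $\sum_if_i=0$, the operators $\Delta_{J\setminus\{i\}}$ have average $\Delta_J$. Using (\ref{EqBessel}), we obtain
\begin{align*}
c(\Delta_J\xi,\xi)&\leq\frac1{|J|}\sum_i\|\Delta_{J\setminus\{i\}}\xi\|^2
=\|\Delta_J\xi\|^2+\frac1{|J|}\sum_i\|\E f_i(S)\zeta(S)\|^2\\
&\leq\|\Delta_J\xi\|^2+\frac2{|J|}(\Delta_J\xi,\xi).
\end{align*}
Thus $\Delta_J^2\geq(c-2/|J|)\Delta_J$.

We reach $I$ after at most seven such steps, and $2k\geq1000$. It remains to note that $\frac1{15}-\frac{14}{1000}>\frac1{20}$.
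\end{proof}

\begin{corollary}\label{CorT}
If $\Lambda$ is a Kazhdan group and $|I|\geq1000$, then $G_I(\Lambda)$ is a Kazhdan group.
\end{corollary}
\begin{proof}
Let $k$ be as above and $J\subset I$ a set with $2k$ elements. Write $J=\Omega\times J_0$. The group $\Lambda\wr\Sym(J_0)$ has property (T). By Lemma \ref{LemBlocks}(2) and Proposition \ref{PropE8}, so does $F_J$. Its Abelian quotient $F_J/G_J$ is then finite, so $G_J$ has property (T). Each $G_S$ with $|S|=k$ lies in such a group $G_J$. Now apply Proposition \ref{PropHalf} and Lemma \ref{LemCrit}.
\end{proof}

We prove Theorem \ref{ThmLaw} in a slightly stronger form, which will be needed in Section \ref{SecMother}. The version in the introduction is the case $Q=P^{A\cup B}$ and $U_\sigma=\pi(\sigma)$.

\begin{theorem}\label{ThmAngle}
Let $I=A\sqcup B\sqcup C$ with $|B|\geq1000$, and let $\pi$ be a unitary representation of $G_I(\Lambda)$. Let $Q$ be an orthogonal projection. Suppose that for each $\sigma\in\Alt(A\cup B)$ there is a unitary operator $U_\sigma$ with $QU_\sigma=Q$ and $U_\sigma P^SU_\sigma^*=P^{\sigma(S)}$ for all $S\subset I$. Then
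$$\|Q(P^{B\cup C}-P^I)\|\leq30\sqrt{|A|/|B|}.$$
\end{theorem}
\begin{proof}
Add the points of $A$ to $B\cup C$ one at a time. This writes $P^{B\cup C}-P^I$ as a sum of $|A|$ mutually orthogonal projections
$$R_a=P^{J\setminus\{a\}}-P^J,\qquad a\in A,$$
where $J$ depends on $a$ and contains $B\cup\{a\}$. We have $\|Q\sum_aR_a\|^2=\|\sum_aQR_aQ\|\leq\sum_a\|QR_a\|^2$. So it suffices to show that $\|QR_a\|\leq30/\sqrt{|B|}$.

Let $\eta$ be a unit vector in the range of $R_a$. For each $i\in B$ choose $\sigma_i\in\Alt(B\cup\{a\})$ with $\sigma_i(a)=i$. Set
$$\eta_i=U_{\sigma_i}\eta\quad\mbox{and}\quad\bar\eta=\frac1{|B|}\sum_{i\in B}\eta_i .$$
The vector $\eta_i$ lies in the range of $P^{J\setminus\{i\}}-P^J$. Hence $P^J\bar\eta=0$. Also $Q\bar\eta=Q\eta$.

Let $S$ be a random subset of $J$ of size $4\lfloor|J|/8\rfloor$. If $i\in S$, then $1+f_i(S)=0$. If $i\notin S$, then $P^S\eta_i=\eta_i$. In both cases $(1+f_i(S))(1-P^S)\eta_i=0$. Therefore
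$$\E(1-P^S)\bar\eta=-\E\Big[(1-P^S)\frac1{|B|}\sum_{i\in B}f_i(S)\eta_i\Big].$$
By (\ref{EqBessel}), the right-hand side has norm at most $\sqrt{2/|B|}$. By Proposition \ref{PropHalf} applied to $J$, the left-hand side has norm at least $\|\bar\eta\|/20$. Thus $\|Q\eta\|\leq\|\bar\eta\|\leq30/\sqrt{|B|}$.
\end{proof}

\section{A Self-Similar Kazhdan Group}\label{SecSelf}

From now on $\K$ is one of $\R$, $\mathbb C$, $\mathbb H$. Correspondingly, $\mu\subset\K^\times$ is $\{\pm1\}$, $\{\pm1,\pm\mathrm i\}$, or the quaternion group of order eight. Set
$$q=15,\qquad n=2^q,\qquad D=\F_2^q .$$
The letter $w$ will run over all finite words in the alphabet $D$, including the empty one. We regard a word $x\in D^j$ also as a tuple $(x_1,\ldots,x_q)$ of vectors in $\F_2^j$, where $x_c$ lists the $c$-th bits of the letters of $x$. Consider the algebra
$$\cA=\prod_wM_{D^{|w|}}(\K).$$

Let $s\in\prod_wM_{|w|}(\F_2)$ be the shift: in each component it sends every basis vector to the next one, and the last one to zero. Let $\cR$ be the unital ring generated by $s$ and its transpose $s^\top$. Let $\cM\subset\prod_w\F_2^{|w|}$ be the $\cR$-module generated by elements $m_0,m_1,\ldots,m_q$, defined as follows. The $w$-component of $m_0$ is the first basis vector, or zero if $w$ is empty. For $1\leq c\leq q$, the $w$-component of $m_c$ is $w_c$.

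For $r\in\cR$, $m\in\cM$, and distinct $c,d\in\{1,\ldots,q\}$ we define three elements of $\cA^\times$. In the $w$-component they act on the basis vectors $e_x$, $x\in D^{|w|}$, through the $w$-components of $r$ and $m$:
\begin{itemize}
\item $T_{cd}(r)$ is the permutation that replaces $x_c$ by $x_c+rx_d$;
\item $X_c(m)$ is the permutation that replaces $x_c$ by $x_c+m$;
\item $Z_c(m)$ multiplies $e_x$ by $(-1)^{m\cdot x_c}$.
\end{itemize}
Let $\Lambda_0$ be the group generated by these elements, and set $\Lambda=\mu\Lambda_0$. Each of the three families is additive in its argument. For distinct $c,d,e$ we have
\begin{equation}\label{EqComm}
\begin{aligned}
{}[T_{cd}(r),T_{de}(r')]&=T_{ce}(rr'),&\quad [T_{cd}(r),X_d(m)]&=X_c(rm),\\
[T_{cd}(r),Z_c(m)]&=Z_d(r^\top m),&\quad [X_c(m),Z_c(m')]&=(-1)^{m\cdot m'} .
\end{aligned}
\end{equation}
The last element is a sign depending on $w$, so it is central in $\cA$. By (\ref{EqComm}), to generate $\Lambda_0$ it is enough to take $r\in\{1,s,s^\top\}$ and $m\in\{m_0,\ldots,m_q\}$.

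\begin{lemma}\label{LemLambda}
The group $\Lambda$ has property (T).
\end{lemma}
\begin{proof}
Let $\bar\Lambda$ be the quotient of $\Lambda_0$ by the central subgroup generated by the signs $(-1)^{m\cdot m'}$. The elements $X_c(m)$ and $Z_c(m)$ generate an Abelian normal subgroup $V$ of $\bar\Lambda$. The group $\bar\Lambda/V$ is a quotient of $EL_q(\cR)$, so it has property (T) by Theorem \ref{ThmKnown}(1).

The group $V$ is the product of the finitely many subgroups
$$\{X_c(rm_i)X_d(r'm_i):r,r'\in\cR\}\quad\mbox{and}\quad\{Z_c(rm_i)Z_d(r'm_i):r,r'\in\cR\}.$$
Each of them is the image of $\cR^2$ under a homomorphism $EL_2(\cR)\ltimes\cR^2\to\bar\Lambda$. In the second case one uses the inverse transpose automorphism of $EL_2(\cR)$. By Theorem \ref{ThmKnown}(2), almost invariant vectors for $\bar\Lambda$ approach the fixed space of each of these subgroups. The projections onto these spaces commute, so the vectors approach the fixed space of $V$. Hence $\bar\Lambda$ has property (T).

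The group $\Lambda_0$ is perfect by (\ref{EqComm}), so it has property (T) by Theorem \ref{ThmKnown}(3). Finally, $\Lambda$ is a quotient of $\mu\times\Lambda_0$.
\end{proof}

Every non-empty word has the form $aw$ with $a\in D$, and $D^{|aw|}=D\times D^{|w|}$. This gives an identification
\begin{equation}\label{EqSelf}
\cA=\K\times\prod_{a\in D}M_D(\cA).
\end{equation}

\begin{proposition}\label{PropSelf}
Let $|I|\geq16$. Under the identification (\ref{EqSelf}),
$$G_I(\Lambda)=G_I(\mu)\times\prod_{a\in D}G_{I\times D}(\Lambda).$$
In particular, for every word $w$ the $w$-component of $G_I(\Lambda)$ is $G_{I\times D^{|w|}}(\mu)$, and it is a direct factor of $G_I(\Lambda)$.
\end{proposition}
\begin{proof}
The signs $(-1)^{m_0\cdot m_c}$, $0\leq c\leq q$, belong to $\Lambda$. They determine whether a word is empty and, if it is not, its first letter. By Lemma \ref{LemSplit},
$$G_I(\Lambda)=G_I(\mu)\times\prod_{a\in D}G_I(\Lambda^a),$$
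where $\Lambda^a\subset GL_D(\cA)$ is the projection of $\Lambda$ to the $a$-th factor in (\ref{EqSelf}). We have to prove that $G_I(\Lambda^a)=G_{I\times D}(\Lambda)$.

With respect to $\F_2^{|aw|}=\F_2\oplus\F_2^{|w|}$, the generators of $\cR$ and $\cM$ restrict to the words $aw$ as follows:
\begin{equation}\label{EqRestr}
s\mapsto\begin{pmatrix}0&0\\ m_0&s\end{pmatrix},\qquad m_0\mapsto(1,0),\qquad m_c\mapsto(a_c,m_c)\quad(1\leq c\leq q).
\end{equation}
Let $\mathsf x_c\in M_D(\R)$ be the permutation of $D$ that changes the $c$-th bit. Let $\mathsf z_c$ be the diagonal matrix with entries $(-1)^{y_c}$, $y\in D$.

(1) We first show that $\Lambda^a\subset F_D(\Lambda)$. By (\ref{EqRestr}), the elements of $\mu$ and the generators $X_c(m_i)$, $Z_c(m_i)$, $T_{cd}(1)$ project to monomial matrices over $\Lambda$. The generator $T_{cd}(s)$ projects to the diagonal matrix with entries $X_c(m_0)^{y_d}T_{cd}(s)$, $y\in D$.

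The generator $T_{cd}(s^\top)$ acts on $(y,x)\in D\times D^{|w|}$ by adding $m_0\cdot x_d$ to $y_c$ and $s^\top x_d$ to $x_c$. So it projects to
$$(1\otimes T_{cd}(s^\top))\cdot Z_d(m_0)_\Pi ,$$
where $\Pi\subset\R^D$ is the $(-1)$-eigenspace of $\mathsf x_c$. This space is spanned by $n/2$ vectors $e_y-e_{y'}$ with disjoint supports. Grouping them in pairs and taking sums and differences, we write $\Pi$ as an orthogonal sum of admissible lines. By (\ref{EqAdd}), $Z_d(m_0)_\Pi\in F_D(\Lambda)$.

Lemma \ref{LemBlocks}(1) now gives $F_I(\Lambda^a)\subset F_{I\times D}(\Lambda)$. Since $\Alt(I)\otimes1\subset\Alt(I\times D)$, we get $G_I(\Lambda^a)\subset G_{I\times D}(\Lambda)$.

(2) The element $ss^\top$ restricts to $0\oplus1$. It follows from (\ref{EqRestr}) that the restriction of $\cR$ contains $0\oplus r$ for all $r\in\cR$. Likewise, the restriction of $\cM$ contains $(1,0)$ and $(0,m)$ for all $m\in\cM$. Hence $\Lambda^a$ contains $1\otimes\Lambda$ and all the matrices $\mathsf x_c$, $\mathsf z_c$.

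Apply Lemma \ref{LemSplit} to the algebra $\cA^D$ of diagonal matrices and the group generated by $1\otimes\Lambda$ and $\mathsf z_1,\ldots,\mathsf z_q$. We see that $G_I(\Lambda^a)$ contains the local subgroup $G_{I\times\{y\}}(\Lambda)$ of every column.

The permutation $(\mathsf x_c)_{\R e_i}$ normalizes $G_I(\Lambda^a)$ and moves only the $i$-th row. It conjugates a $3$-cycle in the column $y$ that meets this row to a $3$-cycle meeting the columns $y$ and $\mathsf x_c(y)$. Therefore $\Alt(I\times D)\subset G_I(\Lambda^a)$. Lemma \ref{LemGen}(2) gives $G_{I\times D}(\Lambda)\subset G_I(\Lambda^a)$.

The last statement of the proposition follows by induction on $|w|$.
\end{proof}

\section{Construction of the Mother Group}\label{SecMother}

We write $[b]=\{1,\ldots,b\}$ and $G_N(\mu)=G_{[N]}(\mu)$. In this section we prove the following result.

\begin{theorem}\label{ThmMother}
There is a Kazhdan group that maps onto $G_N(\mu)$ for every $N\geq n^2+n$.
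\end{theorem}

Every $N\geq n^2+n$ has an expansion
$$N=\sum_{j=0}^{t}b_jn^j,\qquad t\geq1,\qquad n\leq b_j<2n\ \ (j<t),\qquad n\leq b_t<n^2+n .$$
Indeed, choose $b_0\in[n,2n)$ congruent to $N$ modulo $n$. The number $(N-b_0)/n$ is at least $n$. Repeat the procedure with this number until the result is less than $n^2+n$. We suppress the dependence of $t$ and $b_j$ on $N$.

Fix a bijection between $\{n,\ldots,2n-1\}$ and $D$. For $0\leq j\leq t$, let $w(j)$ be the word $b_{j-1}\cdots b_0$ of length $j$. Split the basis of $\K^N$ into \emph{layers}
$$[N]=V_0\sqcup\cdots\sqcup V_t,\qquad V_j=[b_j]\times D^j .$$
Set $I(b,b')=[b]\sqcup([b']\times D)$, so that $V_j\cup V_{j+1}=I(b_j,b_{j+1})\times D^j$.

For $r\in\mathbb Z/3$ and each of the finitely many possible pairs of consecutive digits $(b,b')$, we define a homomorphism
$$\varphi_{r,b,b'}:G_{I(b,b')}(\Lambda)\to\prod_{N\geq n^2+n}GL_N(\K).$$
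In the $N$-th factor, $\varphi_{r,b,b'}(g)$ acts on the block $V_j\cup V_{j+1}$ by the $w(j)$-component of $g$ whenever
$$0\leq j<t,\qquad j\equiv r\pmod3,\qquad (b_j,b_{j+1})=(b,b').$$
It acts as the identity on all other layers.

For a fixed $r$ all these blocks are disjoint. Hence the images of the maps $\varphi_{r,b,b'}$ commute with each other. Let $H_r$ be their product. By Lemma \ref{LemLambda} and Corollary \ref{CorT}, $H_r$ is a Kazhdan group. Set
$$\Gamma=\langle H_0,H_1,H_2\rangle .$$

\begin{lemma}\label{LemPair}
Fix a unitary representation $\pi$ of $\Gamma$, and set $R_r=1-P(H_r)$. Then for every $r\in\mathbb Z/3$,
$$R_rR_{r+1}+R_{r+1}R_r\geq-\tfrac14(R_r+R_{r+1}).$$
\end{lemma}
\begin{proof}
(1) For each possible triple of consecutive digits $\theta=(b,b',b'')$ set
$$A_\theta=[b],\quad B_\theta=[b']\times D,\quad C_\theta=[b'']\times D^2,\quad I_\theta=A_\theta\sqcup B_\theta\sqcup C_\theta .$$
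Note that $A_\theta\cup B_\theta=I(b,b')$ and $B_\theta\cup C_\theta=I(b',b'')\times D$. Define a homomorphism $\psi_\theta$ on $G_{I_\theta}(\Lambda)$ in the same way as above. Namely, $\psi_\theta(g)$ acts on $V_j\cup V_{j+1}\cup V_{j+2}=I_\theta\times D^j$ by the $w(j)$-component of $g$ whenever
$$0\leq j\leq t-2,\qquad j\equiv r\pmod3,\qquad (b_j,b_{j+1},b_{j+2})=\theta .$$
Let $L_\theta$ be the image of $\psi_\theta$. These triple blocks are disjoint, so the groups $L_\theta$ commute with each other.

The group $H_{r+1}$ acts on the blocks $V_{j+1}\cup V_{j+2}$ with $j\equiv r$ and $-1\leq j\leq t-2$, through the words $w(j+1)$. For $j\geq0$ we have $w(j+1)=b_jw(j)$. Thus Proposition \ref{PropSelf} yields
\begin{equation}\label{EqUpper}
H_{r+1}=H'\times\prod_\theta\psi_\theta(G_{B_\theta\cup C_\theta}).
\end{equation}
The factor $H'$ comes from the empty word, that is, from $j=-1$. It is trivial unless $r=2$. In that case it is supported in $V_0\cup V_1$, where $H_r$ and all $L_\theta$ act trivially. So $H'$ commutes with $H_r$ and with every $L_\theta$.

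For $\theta=(b,b',b'')$, $h\in G_{A_\theta\cup B_\theta}$, and $g\in G_{I_\theta}$, the definitions give
\begin{equation}\label{EqLower}
\varphi_{r,b,b'}(h)\,\psi_\theta(g)\,\varphi_{r,b,b'}(h)^{-1}=\psi_\theta(hgh^{-1}).
\end{equation}
The other factors of $H_r$ commute with $L_\theta$. By Lemma \ref{LemGen}(3), the conjugates of $G_{B_\theta\cup C_\theta}$ under $\Alt(A_\theta\cup B_\theta)$ generate $G_{I_\theta}$. Together with (\ref{EqUpper}) and (\ref{EqLower}), this shows that each $L_\theta$ is a normal subgroup of $\langle H_r,H_{r+1}\rangle$.

(2) The finitely many projections $P(L_\theta)$ thus commute with each other and with $\pi(H_r)$ and $\pi(H_{r+1})$. It suffices to prove the inequality on each of their joint eigenspaces.

Suppose that $P(L_\theta)=1$ on the eigenspace for all $\theta$. Then $P(H_{r+1})=P(H')$ there by (\ref{EqUpper}). So $R_r$ and $R_{r+1}$ commute, and the left-hand side of the inequality is positive.

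Suppose now that $P(L_\theta)=0$ on the eigenspace for some $\theta=(b,b',b'')$. Apply Theorem \ref{ThmAngle} to the representation $\pi\circ\psi_\theta$ on this space, with $Q=P(H_r)$ and $U_\sigma=\pi(\varphi_{r,b,b'}(\sigma))$. Its hypotheses hold by (\ref{EqLower}). Here $P^{I_\theta}=0$, and $P(H_{r+1})\leq P^{B_\theta\cup C_\theta}$ by (\ref{EqUpper}). Since $|A_\theta|<2n$ and $|B_\theta|\geq n^2$, we get
$$\|P(H_r)P(H_{r+1})\|\leq30\sqrt{2/n}=\frac{30}{128}<\frac14 .$$
Any two projections satisfy $\|P+P'\|\leq1+\|PP'\|$. Hence $Y=R_r+R_{r+1}\geq\frac34$, and
$$R_rR_{r+1}+R_{r+1}R_r=Y^2-Y\geq-\tfrac14Y.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmMother}]
Adding the three inequalities of Lemma \ref{LemPair}, we obtain
$$(R_0+R_1+R_2)^2\geq\tfrac12(R_0+R_1+R_2).$$
By Lemma \ref{LemCrit}, $\Gamma$ is a Kazhdan group.

Fix $N$. The words $w(j)$ have different lengths, so they are distinct. By the last statement of Proposition \ref{PropSelf}, the image of $H_r$ in $GL_N(\K)$ is the product of the groups $G_{V_j\cup V_{j+1}}(\mu)$ with $j\equiv r$ and $0\leq j<t$. By Lemma \ref{LemGen}(3), the groups $G_{V_j\cup V_{j+1}}(\mu)$, $0\leq j<t$, generate $G_N(\mu)$.
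\end{proof}

\begin{remark}
For $\K=\R$, the generation theorem of \cite{AGR} identifies $F_{[N]}(\mu)$ with $O_N(\mathbb Z[1/2])$, a cocompact lattice in $O_N(\mathbb Q_2)$. Thus Theorem \ref{ThmMother} also gives a common Kazhdan cover for a family of cocompact lattices of unbounded rank. For the non-uniform lattices $SL_{3N}(\mathbb Z)$ such a cover is provided by \cite{EJ}.
\end{remark}

\section{Compact Simple Lie Groups}\label{SecLie}

\begin{lemma}\label{LemDense}
Let $N\geq16$. The group $G_N(\mu)$ is a dense subgroup of $SO(N)$, $SU(N)$, or $Sp(N)$, according as $\K=\R$, $\mathbb C$, or $\mathbb H$.
\end{lemma}
\begin{proof}
The group $G_N(\mu)$ is generated by unitary conjugates of even permutations, so it lies in the indicated connected group. Let $\mathfrak h$ be the Lie algebra of its closure. It is invariant under conjugation by $F_{[N]}(\mu)$.

Let $\K=\R$. The unit vectors $\frac12(e_1+\cdots+e_4)$ and $\frac12(e_4+\cdots+e_7)$ have inner product $\frac14$. The product of the corresponding reflections is a rotation by an angle $\alpha$ with $2\cos\alpha=-\frac74$. This number is not an algebraic integer, so the rotation has infinite order. The quotient $F_{[N]}(\mu)/G_N(\mu)$ is Abelian and generated by finitely many involutions, so it is finite. Therefore $G_N(\mu)$ is infinite and $\mathfrak h\neq0$.

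Let $E_{ij}$ be the matrix units. The diagonal sign matrices act on the lines $\R(E_{ij}-E_{ji})$ by distinct characters, and $\Sym(N)$ permutes these lines transitively. Hence $\mathfrak h=\mathfrak{so}(N)$.

In the other two cases $\mathfrak h$ contains $\mathfrak{so}(N)$ by the real case. Conjugating by diagonal matrices, we get $\zeta E_{ij}-\bar\zeta E_{ji}\in\mathfrak h$ for all $\zeta\in\mu$ and $i\neq j$. These elements span the space of skew-Hermitian matrices with zero diagonal, which generates $\mathfrak{su}(N)$ or $\mathfrak{sp}(N)$, respectively.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmMain}]
It is enough to treat simply connected groups. A finite direct product of Kazhdan groups is a Kazhdan group. So we may divide the Lie groups into finitely many families and find one Kazhdan group for each family.

Theorem \ref{ThmMother} and Lemma \ref{LemDense} settle the families $SU(N)$ and $Sp(N)$ with $N\geq n^2+n$. They also give a Kazhdan group $\Gamma\subset\prod_{N\geq n^2+n}SO(N)$ with dense projections.

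Let $\widetilde\Gamma\subset\prod_N\operatorname{Spin}(N)$ be generated by lifts of finitely many generators of $\Gamma$. It is a central extension of $\Gamma$ by a group of exponent at most two. Its Abelianization is a finitely generated torsion group, hence finite. By Theorem \ref{ThmKnown}(3), $\widetilde\Gamma$ has property (T). The closure of its image in $\operatorname{Spin}(N)$ maps onto $SO(N)$, so it is the whole group.

By the classification of compact simple Lie groups, only finitely many groups of rank at least two remain. They are covered by Theorem \ref{ThmKnown}(4).
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorExp}]
Let $\{\gamma_1,\ldots,\gamma_m\}$ be a symmetric generating set, containing the identity, of the group from Theorem \ref{ThmMain}. By property (T), there is $\varepsilon>0$ such that $\|\frac1m\sum_i\pi(\gamma_i)\|\leq1-\varepsilon$ in every unitary representation of this group without non-zero invariant vectors.

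If $K$ has rank at least two, let $g_i$ be the image of $\gamma_i$ under a homomorphism with dense image in $K$. In a continuous representation of $K$, a vector fixed by all $g_i$ is fixed by $K$. This gives the required bound. The two remaining groups, $SU(2)$ and $SO(3)$, have finite subsets with a spectral gap by \cite{Dri,BS}. It remains to increase $k$ and decrease $\varepsilon$ to include them.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGR} M. Amy, A. Glaudell, N. Ross, \emph{Number-theoretic characterizations of some restricted Clifford+T circuits}, Quantum 4 (2020).

\bibitem{BHV} B. Bekka, P. de la Harpe, A. Valette, \emph{Kazhdan's Property (T)}, Cambridge University Press, 2008.

\bibitem{BS} Y. Benoist, N. de Saxc\'e, \emph{A spectral gap theorem in simple Lie groups}, Invent. Math. 205 (2016).

\bibitem{BG} J. Bourgain, A. Gamburd, \emph{A spectral gap theorem in $SU(d)$}, J. Eur. Math. Soc. 14 (2012).

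\bibitem{BGT} E. Breuillard, B. Green, T. Tao, \emph{Suzuki groups as expanders}, Groups Geom. Dyn. 5 (2011).

\bibitem{CCL} E. Carlen, M. Carvalho, M. Loss, \emph{Determination of the spectral gap for Kac's master equation and related stochastic evolution}, Acta Math. 191 (2003).

\bibitem{CHH} C.-F. Chen, J. Haah, J. Haferkamp, Y. Liu, T. Metger, X. Tan, \emph{Incompressibility and spectral gaps of random circuits}, arXiv:2406.07478.

\bibitem{CS} J. Conway, N. Sloane, \emph{Sphere Packings, Lattices and Groups}, 3rd ed., Springer, 1999.

\bibitem{Cor} Y. de Cornulier, \emph{Dense subgroups with Property (T) in Lie groups}, Comment. Math. Helv. 83 (2008).

\bibitem{Dri} V. Drinfeld, \emph{Finitely additive measures on $S^2$ and $S^3$, invariant with respect to rotations}, Funct. Anal. Appl. 18 (1984).

\bibitem{DM} A. Dudko, K. Medynets, \emph{On characters of inductive limits of symmetric groups}, J. Funct. Anal. 264 (2013).

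\bibitem{DM2} A. Dudko, C. Medynets, \emph{Characters and $II_1$-factor representations of full groups of Cantor minimal systems}, arXiv:2602.16885.

\bibitem{DJ} J. Dymara, T. Januszkiewicz, \emph{Cohomology of buildings and their automorphism groups}, Invent. Math. 150 (2002).

\bibitem{EJ} M. Ershov, A. Jaikin-Zapirain, \emph{Property (T) for noncommutative universal lattices}, Invent. Math. 179 (2010).

\bibitem{EJK} M. Ershov, A. Jaikin-Zapirain, M. Kassabov, \emph{Property (T) for groups graded by root systems}, Mem. Amer. Math. Soc. 249 (2017).

\bibitem{HH} M. Hastings, A. Harrow, \emph{Classical and quantum tensor product expanders}, Quantum Inf. Comput. 9 (2009).

\bibitem{KKN} M. Kaluba, D. Kielak, P. Nowak, \emph{On property (T) for $\mathrm{Aut}(F_n)$ and $SL_n(\mathbb Z)$}, Ann. of Math. 193 (2021).

\bibitem{KasS} M. Kassabov, \emph{Symmetric groups and expander graphs}, Invent. Math. 170 (2007).

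\bibitem{KasU} M. Kassabov, \emph{Universal lattices and unbounded rank expanders}, Invent. Math. 170 (2007).

\bibitem{KLN} M. Kassabov, A. Lubotzky, N. Nikolov, \emph{Finite simple groups as expanders}, Proc. Natl. Acad. Sci. USA 103 (2006).

\bibitem{Kna} S. Knabe, \emph{Energy gaps and elementary excitations for certain VBS-quantum antiferromagnets}, J. Stat. Phys. 52 (1988).

\bibitem{Mar} G. Margulis, \emph{Some remarks on invariant means}, Monatsh. Math. 90 (1980).

\bibitem{Sul} D. Sullivan, \emph{For $n>3$ there is only one finitely additive rotationally invariant measure on the $n$-sphere defined on all Lebesgue measurable subsets}, Bull. Amer. Math. Soc. 4 (1981).

\bibitem{Zim} R. Zimmer, \emph{Kazhdan groups acting on compact manifolds}, Invent. Math. 75 (1984).

\end{thebibliography}

\end{document}
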